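\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\DP}{\mathrm{DP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{A 1.638-Approximation Algorithm for the Stacker Crane Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Stacker Crane Problem (SCP) asks for a shortest tour of a vehicle that carries objects, one at a time, from their pickup points to their delivery points in a weighted graph. It can be solved exactly when the topology of the graph is fixed. On arbitrary graphs, the best published approximation ratio is the $9/5$ obtained by Frederickson, Hecht and Kim in 1978.

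We give a deterministic polynomial-time algorithm with ratio $(9-\sqrt6)/4+\eps$ on arbitrary graphs, for every fixed $\eps>0$. For small $\eps$ this is below $1.638$. The ratio is $3/2+\eps$ whenever the crane is loaded for at least half of an optimal tour. The algorithm is a local search over circulations in which the price of being disconnected rises gradually. Its main ingredient is a polynomial-time method for finding improving exchanges of unbounded size.
\end{abstract}

\section{Introduction}

A stacker crane holds one object at a time and does not put it down before reaching its destination. Given pickup and delivery locations in a weighted undirected graph, the stacker crane problem (SCP) asks for a shortest tour that moves every object. It is the unit-capacity case of the dial-a-ride problem. When every object is delivered where it is picked up, it is the metric traveling salesman problem (TSP).

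Efficient exact algorithms are known for restricted layouts. Atallah and Kosaraju \cite{AK88} and Frederickson \cite{Fre93} treated paths and cycles. Chen, Shi and Xu \cite{CSX24} extended this to every fixed topology, by enumerating the circulations close to a min-cost circulation and connecting each of them optimally. Once the topology is part of the input, the problem is NP-hard already on trees \cite{FG93}. For general layouts, the central question is therefore how well it can be approximated.

Write the optimal cost as $\OPT=A+D$, where $A$ is the loaded travel, which is the same in every tour, and $D$ is the empty travel of an optimal tour. Frederickson, Hecht and Kim \cite{FHK78} gave two algorithms, whose tours cost at most
\begin{equation}\label{eq:fhk}
A+3D\qquad\text{and}\qquad 2A+\tfrac32D .
\end{equation}
The better of the two is a $9/5$-approximation, and this is still the ratio quoted in recent work \cite{ZX26}. In contrast, metric TSP has a $3/2$-approximation \cite{Chr76,Ser78} and even a slightly better one \cite{KKO21}. So does the rural postman problem, in which a request may be traversed in either direction \cite{LLLXY26}.

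\paragraph*{Our Contributions}
We improve the ratio for SCP from $9/5$ to $(9-\sqrt6)/4+\eps\approx1.6376+\eps$, which closes more than half of the gap to $3/2$. More precisely, we compute one tour whose cost, for every $\rho\in[0,1]$, is at most
\[
\min\Bigl\{(2-\rho)A+(2-\rho+\rho^2)D,\ \ \bigl(2-\tfrac\rho2\bigr)A+\tfrac{3+\rho^2}{2}D\Bigr\}+\eps\,\OPT .
\]
See Theorem~\ref{thm:main}. In particular, up to $\eps\,\OPT$, the bound $A+3D$ in \eqref{eq:fhk} becomes $A+2D$. Like the algorithm of \cite{CSX24}, ours searches over circulations and pays separately for connecting them. It makes no assumption on the graph.

\section{Preliminaries}

We use the mixed graph formulation of \cite{FHK78}. As there, carrying an object costs at least as much as making the same trip empty.

\begin{problem}[Stacker Crane Problem (SCP)]
The input is a connected undirected graph $G$ with nonnegative edge costs, and a list $R$ of $p\ge1$ arcs called \emph{requests}. Loops and repetitions are allowed. The cost of a request is at least the distance in $G$ between its ends. The task is to find a cheapest closed walk that uses every request exactly once, in its direction, and otherwise uses edges of $G$.
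\end{problem}

Let $V$ be the set of ends of requests and let $d$ be the distance in $G$. We identify points at distance zero, so $(V,d)$ is a metric space with at most $2p$ points. We take the cost of each request $(s,t)$ to be exactly $d(s,t)$. This subtracts the same amount from $A$ and from the cost of every tour, which is harmless because $A$ has coefficient at least $1$ in our bounds on tours.

Throughout, $\eta\le 1/4$ is a positive constant such that $1/\eta$ is an integer. Until Section~\ref{sec:together} we assume that
\begin{equation}\label{eq:integral}
\text{all distances are integers and }\OPT\le 3p/\eta .
\end{equation}
This will be arranged by rounding. ``Polynomial'' always means polynomial for fixed $\eta$.

\subsection{Circulations}

An \emph{arc} is an ordered pair of points. Apart from requests, arcs are never loops. For multisets of arcs, $X+Y$ is the union with multiplicities, $d(X)$ is the total length, and $\partial X\in\mathbb Z^V$ is the vector of out-degrees minus in-degrees. We call $X$ a \emph{circulation} if $\partial X=0$. For $b\in\mathbb Z^V$ let
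\[
\|b\|=\min\{d(Z):\partial Z=-b\},
\]
which is infinite unless the entries of $b$ sum to zero. This function is subadditive and can be evaluated by a min-cost flow computation. We write $b|_U$ for $b$ with its entries outside $U$ set to zero.

A \emph{completion} is a multiset $M$ of arcs such that $R+M$ is a circulation. If $R+M$ is also connected on $V$, an Euler circuit gives a tour of cost $A+d(M)$, where $A=d(R)$. Let $M^*$ be the completion formed by the empty trips between consecutive requests of an optimal tour. It has at most $p$ arcs, $d(M^*)=D$, and $R+M^*$ is connected.

\subsection{Connection cost}

For a multiset $M$ of arcs, let $\kappa(M)$ be the minimum length of a set $K$ of undirected edges such that $R+M+K$ is connected on $V$. It is the length of a minimum spanning tree after contracting $R+M$. Clearly $\kappa(M)\le\kappa(\emptyset)\le D$.

For $r>0$, add to $R+M$ all edges of length at most $r$. The components of the resulting graph are the \emph{$r$-clusters} of $M$. Let $n_r(M)+1$ be their number. Kruskal's algorithm picks exactly $n_r(M)$ edges longer than $r$, so
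\begin{equation}\label{eq:kruskal}
\kappa(M)=\int_0^\infty n_r(M)\,dr .
\end{equation}
Suppose $M\subseteq M'$. An arc $e$ that joins two $r$-clusters of $M'$ also joins two $r$-clusters of $M$. Hence
\begin{equation}\label{eq:super}
0\le\kappa(M')-\kappa(M'+e)\le\kappa(M)-\kappa(M+e).
\end{equation}

The \emph{return} of a non-loop request $(s,t)$ is the arc $(t,s)$. A \emph{state} is a completion $M$ in which some arcs are \emph{marked}, where the marked arcs are the returns of distinct members of $R$. The initial state $M_0$ consists of all returns, all marked. For $\alpha\in\{\frac12,1\}$, put $c_\alpha(e)=\alpha d(e)$ if $e$ is marked and $c_\alpha(e)=d(e)$ otherwise. The \emph{potential} of a state at \emph{price} $\lambda$ is
\[
\Phi_{\alpha,\lambda}(M)=c_\alpha(M)+\lambda\,\kappa(M).
\]

\subsection{Techniques}

The two algorithms of \cite{FHK78} can be viewed as follows. The first takes a shortest completion and doubles the connecting edges. The second takes $M_0$ and corrects the parity of the connecting edges as in Christofides' algorithm. Neither takes connectivity into account when choosing the completion. Our algorithm does, in three steps.
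\begin{enumerate}
\item At a fixed price $\lambda$, lower the potential until, up to a small error,
\begin{equation}\label{eq:goal}
c_\alpha(M)+2\lambda\kappa(M)\le(1+\lambda)D .
\end{equation}
\item Repeat this while raising $\lambda$ slowly from $0$ to $2\alpha$.
\item Turn the last state into a tour, by doubling if $\alpha=1$ and by parity correction if $\alpha=\frac12$.
\end{enumerate}

Inequality \eqref{eq:goal} comes from the circulation that inserts $M^*$ and deletes $M$. Its cycles are possible exchanges, and \eqref{eq:goal} holds if none of them is improving. This kind of exchange argument is familiar from submodular maximization over matchings \cite{LSV10,CRSVZ26}. We price deletions by ordered marginal values, as in \cite{War11}. Progress is measured by the drop in a spanning tree, as in algorithms for Steiner tree \cite{Zel96,TZ22}, and the changing objective in step 2 resembles that of Feldman \cite{Fel21}.

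The main difficulty is to find an improving exchange. The cycles may be long, and cutting them into pieces with few arcs creates imbalances that are expensive to repair. Moreover, the connectivity gains of the arcs of a cycle do not add up, so a negative cycle computation does not apply. Section~\ref{sec:improve} resolves this with two geometric facts.

First, at small extra cost, every circulation splits into closed walks that make no long detours, and a dynamic program of constant depth can recover almost all of such a walk. Guessing the edges that cross level sets of a distance function goes back to Blum et al.~\cite{BCKLMM07}, and recursive dynamic programs of this type were developed for path TSP \cite{TV19,TVZ22,Li26}. Ours can enforce constraints only between nearby arcs. The second fact makes this sufficient: almost all of the connectivity gain has a certificate involving only nearby arcs, even when the clusters are large. Its proof sums a measure of non-flatness over all scales, in the spirit of Jones \cite{Jon90}.

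\section{Improvement result}\label{sec:improve}

This section proves that a state violating \eqref{eq:goal} by more than $42\eta\,\OPT$ can be improved in polynomial time.

\subsection{Circulations with Local Conflicts}

Fix a constant $C\ge1$. We start with an abstract packing problem.

\begin{definition}
An \emph{item} $i$ consists of an arc, whose length is denoted by $d(i)$, a rational \emph{value} $\val(i)\le d(i)$, and a \emph{footprint}. The footprint is a subset of $V$ that contains both ends of the arc and has diameter at most $C\,d(i)$. An \emph{item system} is a set $\mathcal I$ of items with a symmetric \emph{conflict} relation, in which two items can conflict only if their footprints intersect.
\end{definition}

Different items may have the same arc. We treat a set of items also as the multiset of its arcs.

\begin{proposition}\label{prop:packing}
There is a polynomial-time algorithm that, given an item system, either fails or finds a conflict-free set $X$ of items with $\val(X)>\|\partial X\|$. It does not fail if some conflict-free set $X^*$ is a circulation and satisfies $\val(X^*)>\eta\,d(X^*)$.
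\end{proposition}

Let $\gamma=1+4/\eta$. A walk is \emph{straight} if the length of each of its subwalks is at most $\gamma$ times the distance between the ends of that subwalk. We first decompose $X^*$.

\begin{lemma}\label{lem:straight}
To any circulation $X$ one can add at most $2|X|$ arcs, of total length at most $\eta\,d(X)/2$, so that the result splits into closed walks, each consisting of a straight walk followed by one or two arcs.
\end{lemma}

\begin{proof}
Treat each component separately. Append the arcs of an Euler circuit one by one to an initially empty walk $P$. We maintain that $P$ without its last arc is straight. After each arc is appended, repeat the following step until $P$ is straight.

Some suffix $P'$ of $P$, say from $u$ to $v$, has $d(P')>\gamma\,d(u,v)$. Output the closed walk formed by $P'$ and a new arc $(v,u)$, and replace $P'$ in $P$ by a new arc $(u,v)$. If $u=v$, omit both new arcs. The output walk has the required form, and the invariant is preserved.

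Each $P'$ has at least two arcs, so there are at most $|X|$ steps. At the end $P$ is closed and straight, hence empty. Let $\delta$ be the sum of $d(u,v)$ over all steps. The suffixes have total length $d(X)+\delta$, so $\gamma\delta\le d(X)+\delta$. The added length is $2\delta\le 2d(X)/(\gamma-1)=\eta\,d(X)/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:packing}]
For every arc $e$, add $2|\mathcal I|$ \emph{filler} items with arc $e$, value $-d(e)$, no conflicts, and the two ends of $e$ as footprint. By subadditivity, removing the fillers from a set $X$ does not decrease $\val(X)-\|\partial X\|$. We may therefore search in the enlarged system.

Let $k=4C\gamma(1+C\gamma)$. For an integer $H$ and $0\le t\le H$ put
\[
\beta_t=\prod_{s=t}^{H-1}\Bigl(1-\frac{1}{4\gamma(1+ks)}\Bigr).
\]
The harmonic series diverges, so we can fix a constant $H$ with $\beta_0\le\eta/8$.

\medskip\noindent\emph{The dynamic program.}
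Given a center $z\in V$, an integer \emph{threshold} $\theta$ \emph{cuts} an item if its footprint contains points $u,v$ with $d(z,u)\le\theta<d(z,v)$. The thresholds that cut an item $i$ are consecutive, and there are at most $C\,d(i)$ of them.

The table has an entry $\DP_t(U,B)$ for every $0\le t\le H$, every set $B$ of at most $2+2kt$ items, and every set $U$ obtained by intersecting $V$ with $t$ sets of the form $\{v:\theta<d(z,v)\le\theta'\}$. The items of $B$ are regarded as already chosen. If $B$ has a conflict, the entry is $-\infty$. Otherwise $\DP_H(U,B)=-\|(\partial B)|_U\|$, and for $t<H$
\begin{equation}\label{eq:dp}
\DP_t(U,B)=\max\Bigl\{\val(Y)+\sum_{j=1}^m\DP_{t+1}(U_j,B_j)\Bigr\}.
\end{equation}
The maximum is over a center $z$, thresholds $-1=\theta_0<\dots<\theta_m=\diam V$, and a set $Y$ of items outside $B$ with footprints contained in $U$. Writing $Y_j$ for the items of $Y$ cut by $\theta_j$, we require $Y=\bigcup_jY_j$ and $|Y_j|\le k$ for all $j$. The subproblems are
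\[
U_j=\{v\in U:\theta_{j-1}<d(z,v)\le\theta_j\},\qquad B_j=B\cup Y_{j-1}\cup Y_j .
\]

The table has polynomial size. For a fixed center, \eqref{eq:dp} is a longest path problem in an acyclic graph whose nodes are the polynomially many possible pairs $(\theta_j,Y_j)$. A step from $(\theta',Y')$ to $(\theta'',Y'')$ is allowed if $\theta'<\theta''$ and every item cut by both thresholds belongs to both sets or to neither. Its weight is $\val(Y''\setminus Y')$ plus the entry for the corresponding subproblem. Since the thresholds cutting an item are consecutive, the paths from $(-1,\emptyset)$ to $(\diam V,\emptyset)$ correspond exactly to the choices in \eqref{eq:dp}.

\medskip\noindent\emph{Every finite entry is realized.}
We claim that backtracking from a finite entry gives a set $X$ of items outside $B$, with footprints in $U$, such that $B\cup X$ is conflict-free and
\[
\val(X)-\bigl\|\partial(B\cup X)|_U\bigr\|\ge\DP_t(U,B).
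\]
For $t=H$ take $X=\emptyset$. For $t<H$ take $X=Y\cup X_1\cup\dots\cup X_m$, where $X_j$ comes from the $j$th subproblem. This union is disjoint, because no item of $Y$ has its footprint inside a single $U_j$. Every item of $B\cup X$ whose footprint meets $U_j$ lies in $B_j\cup X_j$. Two conflicting items of $B\cup X$ cannot both be in $B$, so their footprints would share a point of some $U_j$, contrary to induction. Also $\partial(B\cup X)|_{U_j}=\partial(B_j\cup X_j)|_{U_j}$, and the inequality follows from subadditivity.

The algorithm maximizes $\val(B)+\DP_0(V,B)$ over $|B|\le2$. If the maximum is positive, it returns $B\cup X$, and otherwise it fails.

\medskip\noindent\emph{A straight walk is almost recovered.}
Apply Lemma~\ref{lem:straight} to $X^*$, using distinct fillers for the added arcs. Let $W$ be one of the closed walks. It is a conflict-free set of items, made of a straight walk $P$ and a set $B_W$ of one or two items.

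Consider a table entry with $B_W\subseteq B\subseteq W$ such that each item of $W\setminus B$ has its footprint either inside $U$ or disjoint from $U$. Let $I$ be the set of items of the first kind. We claim that
\begin{equation}\label{eq:recover}
\DP_t(U,B)\ge\val(I)-2\beta_t\,d(I).
\end{equation}
For $t=H$ we have $(\partial B)|_U+\partial I=(\partial W)|_U=0$. Thus the entry is at least $-d(I)\ge\val(I)-2d(I)$.

Now let $t<H$. If $I=\emptyset$, take $m=1$ and $Y=\emptyset$ and use induction. Otherwise, split $I$ into maximal runs of consecutive items of $P$. The item of $W$ after a run starts in $U$ and is not in $I$, so it is in $B$. Hence there are at most $2+2kt$ runs. Let a run of maximum length go from $z$ to $z'$, and put $\Delta=d(z,z')$. Since $P$ is straight, this run has length at most $\gamma\Delta$. Consequently
\[
d(I)\le(2+2kt)\gamma\Delta,\qquad d(i)\le\gamma\Delta\quad\text{for all }i\in I .
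\]

Use $z$ as the center, and let $I'$ be the items of $I$ cut by one of the thresholds $0,\dots,\Delta-1$. Their footprints lie within distance $(1+C\gamma)\Delta$ of $z$. Straightness, applied to the subwalk of $P$ from the first to the last item of $I'$, gives $d(I')\le2\gamma(1+C\gamma)\Delta$. These $\Delta$ thresholds therefore cut items of $I$ at most $C\,d(I')\le k\Delta/2$ times in total. So at least $\Delta/2$ of them cut at most $k$ items of $I$ each. Take all such thresholds as $\theta_1,\dots,\theta_{m-1}$, and let $Y$ be the items of $I$ that they cut.

The run from $z$ to $z'$ crosses each of these thresholds, and an arc of length $\ell$ crosses at most $\ell$ of them. Hence
\[
d(Y)\ge\frac\Delta2\ge\frac{d(I)}{4\gamma(1+kt)} .
\]
Each item of $I\setminus Y$ has its footprint in a single $U_j$, so the induction hypothesis applies to all the subproblems. It gives
\[
\DP_t(U,B)\ge\val(I)-2\beta_{t+1}\bigl(d(I)-d(Y)\bigr)\ge\val(I)-2\beta_t\,d(I),
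\]
which proves \eqref{eq:recover}.

In particular $\val(B_W)+\DP_0(V,B_W)\ge\val(W)-\eta\,d(W)/4$. The closed walks have total value at least $\val(X^*)-\eta\,d(X^*)/2$ and total length at most $2d(X^*)$. So the right-hand sides sum to at least $\val(X^*)-\eta\,d(X^*)>0$, and one of them is positive.
\end{proof}

\subsection{Connectivity and Small Cells}

Fix a completion $M$. All clusters in this subsection are those of $M$. Write $n_r=n_r(M)$ and
\[
\Lambda=A+d(M)+\kappa(M),
\]
so that $\diam V\le\Lambda$.

A \emph{scale} is a number $r=(1+\eta)^j$ with $j\in\mathbb Z$, and its \emph{weight} is $\omega_r=r-r/(1+\eta)$. Sums over $r$ range over scales. For $x\ge0$ and every nonincreasing function $f\ge0$,
\begin{equation}\label{eq:scales}
\sum_{r\le x}\omega_r\le x,\qquad
(1-\eta)\int_0^\infty f\le\sum_r\omega_rf(r)\le\int_0^\infty f .
\end{equation}
Let $q$ be the least integer for which $N=(1+\eta)^q$ is at least $1/\eta$. An \emph{$r$-link} is an arc of length at most $Nr$ whose ends are in different $r$-clusters. Its length exceeds $r$, so an arc is an $r$-link for at most $q$ scales. The $Nr$-clusters are obtained by merging $r$-clusters along all $r$-links.

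The \emph{rank} of a multigraph is the number of edges in a spanning forest, with directions ignored. Let $\rk_r(Y)=n_r(M)-n_r(M+Y)$. This is the rank of $Y$ after each $r$-cluster is shrunk to a node. It is nonincreasing in $r$, so \eqref{eq:kruskal} and \eqref{eq:scales} give
\begin{equation}\label{eq:gain}
\kappa(M)-\kappa(M+Y)\ge\sum_r\omega_r\rk_r(Y).
\end{equation}

An $r$-cluster may have diameter far larger than $r$, and then it does not fit in the footprint of an $r$-link. We replace the clusters by small sets without losing much rank. Let $L=(1+7q+20N)/\eta$.

\begin{proposition}\label{prop:cells}
For each scale $r$ one can compute in polynomial time disjoint subsets of $V$ of diameter at most $Lr$, called \emph{$r$-cells}, with the following property. Let $\rk'_r(Y)$ be the rank of $Y$ after each $r$-cell is shrunk to a node and all remaining points are merged into one node $*$. There are numbers $b_r\ge0$ with $\sum_r\omega_rb_r\le2\eta\Lambda$ such that every multiset $Y$ of $r$-links satisfies
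\[
\rk_r(Y)-b_r\le\rk'_r(Y)\le\rk_r(Y).
\]
\end{proposition}

The idea is that most large clusters are nearly straight corridors placed end to end. Such a corridor is a cut node of the graph of links, so it can be split in two without changing any rank.

\begin{proof}
Fix $r$ and an $Nr$-cluster $Q$. Choose $a\in Q$ at distance $\diam Q$ from some point of $Q$, and let $h(v)=d(a,v)$ for $v\in Q$. For each $r$-cluster $S\subseteq Q$, let $I_S=[\min h(S),\max h(S)]$, and let $J_S$ be this closed interval extended by $Nr$ at both ends. Put
\[
G_S=I_S\setminus\bigcup_{S'\ne S}J_{S'},
\]
where $S'$ ranges over the $r$-clusters in $Q$.

If $\diam S\le Lr$, make $S$ a cell. Otherwise, call $\theta\in G_S$ a \emph{gate} of $S$ if $S^-=\{v\in S:h(v)\le\theta\}$ has diameter at most $Lr$. If there is a gate, fix one, make $S^-$ a cell, and put $S^+=S\setminus S^-$. If there is none, call $S$ \emph{bad}. The set $G_S$ is a union of at most $|V|$ intervals and $S^-$ changes only at values of $h$, so this takes polynomial time. Let $b_r$ be the number of bad clusters over all $Q$.

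\medskip\noindent\emph{The ranks.}
The chosen gates in $Q$ are distinct, and they divide $Q$ into \emph{layers} according to the value of $h$. If an $r$-link had ends $u,v$ with $h(u)\le\theta<h(v)$, where $\theta$ is the gate of $S$, then both values would be within $Nr$ of $\theta$. Both ends would then be in $S$, which is impossible. So every $r$-link stays in one layer. The same holds for every unsplit cluster and for every half $S^-$ or $S^+$. The halves of $S$ lie in the two layers adjacent to its gate.

Consider the multigraph formed by $Y$ on the unsplit clusters and the halves. It is the disjoint union of its layers. Identifying each $S^-$ with $S^+$ glues the layers of each $Q$ into a chain at single nodes. This does not change the rank, so the multigraph has rank $\rk_r(Y)$. If instead we merge all the halves $S^+$ into $*$, the rank is again unchanged, because each layer contains at most one of them. Merging a bad cluster into $*$ then lowers the rank by zero or one. This proves both inequalities.

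\medskip\noindent\emph{The number of bad clusters.}
For $S\subseteq V$, let $\per S$ be the maximum of $d(x,y)+d(y,z)+d(z,x)$ over $x,y,z\in S$, not necessarily distinct. Thus $2\diam S\le\per S\le3\diam S$. For an $r$-cluster $S$, let $g_S$ be the measure of $G_S$. Since $g_S\le\diam S$, the \emph{defect} $\per S-2g_S$ is nonnegative.

A bad cluster has defect at least $Lr$. This is clear if $G_S$ is empty. Otherwise let $z\in S$ maximize $h$. For each $\theta\in G_S$ there are $x,y\in S$ with $h(x),h(y)\le\theta$ and $d(x,y)>Lr$. Hence $\per S\ge Lr+2(h(z)-\theta)$. Now let $\theta$ tend to $\inf G_S$ and use $g_S\le h(z)-\inf G_S$.

Suppose that $Q$ contains $m$ clusters of scale $r$. They are connected by links, so the intervals $J_S$ cover $[0,\diam Q]$. The points covered exactly once therefore have measure at least $2\diam Q-\sum_S|J_S|$. All but $2Nrm$ of this measure lies in the sets $G_S$, and $|J_S|\le\diam S+2Nr$. Thus $\sum_Sg_S\ge2\diam Q-\sum_S\diam S-4Nrm$, that is,
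\begin{equation}\label{eq:overlap}
\sum_S(2\diam S-2g_S)\le4\Bigl(\sum_S\diam S-\diam Q\Bigr)+8Nrm .
\end{equation}

Next, take a spanning tree of links on these $m$ clusters, and three points attaining $\per Q$. Let $S_Q$ be the median, in this tree, of the clusters containing the three points. Move each point along its tree path until it enters $S_Q$. The three paths share only $S_Q$, so the total distance moved is at most $\sum_{S\ne S_Q}\diam S+Nrm$. The perimeter changes by at most twice this distance. Therefore $\per Q\le\per S_Q+2\sum_{S\ne S_Q}\diam S+2Nrm$, that is,
\begin{equation}\label{eq:fat}
\sum_{S\ne S_Q}(\per S-2\diam S)\le\sum_S\per S-\per Q+2Nrm .
\end{equation}

Put $\psi(S)=\per S+4\diam S$. Adding \eqref{eq:overlap} and \eqref{eq:fat} gives
\[
\sum_{S\ne S_Q}(\per S-2g_S)\le\sum_S\psi(S)-\psi(Q)+20Nr(m-1).
\]
Here we used $m\le2(m-1)$ for $m\ge2$, while for $m=1$ both sides are zero. Let $\Psi_r$ be the sum of $\psi$ over all $r$-clusters. There are $n_{Nr}+1$ exceptional clusters $S_Q$, so summing over $Q$ yields
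\begin{equation}\label{eq:bad}
b_r\le1+n_{Nr}+\frac{\Psi_r-\Psi_{Nr}+20Nr\,n_r}{Lr},
\end{equation}
and the fraction is nonnegative at every scale.

Finally, multiply by $\omega_r$ and sum. Since $b_r=0$ for $r\ge\Lambda/L$, the term $1$ is needed only below that value, and it contributes at most $\Lambda/L$. Since $\omega_r=\omega_{Nr}/N$, the term $n_{Nr}$ contributes at most $\kappa(M)/N\le\eta\Lambda$. For $r<1$ the clusters are the components of $R+M$, so $\Psi_r$ is constant there and at most $7\Lambda$. Hence $\sum_r(\Psi_r-\Psi_{Nr})$ telescopes to at most $7q\Lambda$. As $\omega_r/r$ is a constant below $1$, we obtain
\[
\sum_r\omega_rb_r\le\eta\Lambda+\frac{(1+7q+20N)\Lambda}{L}=2\eta\Lambda . \qedhere
\]
\end{proof}

\subsection{Improving a State}

\begin{theorem}\label{thm:improve}
Let $\alpha\in\{\frac12,1\}$, let $\lambda\in[0,2]$ be rational, and let $M$ be a state with $c_\alpha(M)\le2\,\OPT$. There is a polynomial-time procedure \textsc{Improve} that either returns a state $M'$ with $\Phi_{\alpha,\lambda}(M')<\Phi_{\alpha,\lambda}(M)$ or fails. If it fails, then
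\[
c_\alpha(M)+2\lambda\kappa(M)\le(1+\lambda)D+42\eta\,\OPT .
\]
\end{theorem}

\begin{proof}
We have $|M|\le d(M)\le4\,\OPT$, which is polynomial by \eqref{eq:integral}. Also $\Lambda+D\le6\,\OPT$. List the arcs of $M$ as $e_1,e_2,\dots$ and put
\[
w(e_i)=\kappa(e_1+\dots+e_{i-1})-\kappa(e_1+\dots+e_i)\ge0 .
\]
Then $w(M)=\kappa(\emptyset)-\kappa(M)\le D-\kappa(M)$. For every $E\subseteq M$ and every multiset $Y$,
\begin{equation}\label{eq:loss}
\kappa(M-E+Y)\le\kappa(M+Y)+w(E).
\end{equation}
To see this, restore the arcs of $E$ in the order of the list and apply \eqref{eq:super} to each.

\medskip\noindent\emph{The items.}
Compute the cells of Proposition~\ref{prop:cells} for the scales in $[1/N,\diam V)$. No other scale has links. The \emph{$r$-nodes} are the $r$-cells and $*$. There are two kinds of items.
\begin{itemize}
\item Each arc $e=(u,v)$ in the list of $M$ has a \emph{deletion item} with arc $(v,u)$, footprint $\{u,v\}$, and value $c_\alpha(e)-\lambda w(e)$.
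\item An \emph{insertion item} consists of any arc $e$, a copy number in $\{1,\dots,p\}$, and at most one \emph{claim} at each scale. A claim at scale $r$ is allowed only if $e$ is an $r$-link joining two different $r$-nodes. It names one of them, which must be a cell, as the \emph{child}, and the other as the \emph{parent}. It also gives both of them labels in $\{0,\dots,|V|\}$. The child must get the larger label, and $*$ can only get label $0$. The footprint consists of the ends of $e$ and all cells named in the claims. The value is $-d(e)$, plus $\lambda\omega_r$ for each scale $r$ with a claim.
\end{itemize}
Two insertion items conflict if, at some scale, their claims have the same child or give different labels to the same cell. There are no other conflicts.

An item has at most $q$ claims, so there are polynomially many items. All claims on $e$ are at scales below $d(e)$. Hence the footprint has diameter at most $(1+2L)d(e)$, and by \eqref{eq:scales} the value is at most $(\lambda-1)d(e)\le d(e)$. Conflicting items have a common cell in their footprints. So this is an item system with $C=1+2L$. Run the algorithm of Proposition~\ref{prop:packing}, and fail if it fails.

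\medskip\noindent\emph{Success.}
Suppose it returns $X$. Let $E$ and $Y$ be the arcs that $X$ deletes and inserts. Choose $Z$ with $\partial Z=-\partial X$ and $d(Z)<\val(X)$. Then $M'=M-E+Y+Z$ is a completion. We leave the new arcs unmarked.

At a fixed scale $r$, direct the claimed links from child to parent. Each node has out-degree at most one, so any cycle would be a directed cycle. This is impossible, because the labels are consistent and decrease along these links. The claimed links thus form a forest on the $r$-nodes. By Proposition~\ref{prop:cells} there are at most $\rk_r(Y)$ of them. Together with \eqref{eq:gain} and \eqref{eq:loss}, this gives
\[
\Phi_{\alpha,\lambda}(M)-\Phi_{\alpha,\lambda}(M')\ge\val(X)-d(Z)>0 .
\]

\medskip\noindent\emph{Failure.}
We construct a conflict-free circulation from the optimal tour. Since $R+M^*$ is connected, $\rk_r(M^*)=n_r$. Let $t_r$ be the number of arcs of $M^*$ longer than $Nr$. By \eqref{eq:scales}, $\sum_r\omega_rt_r\le D/N\le\eta D$. By Proposition~\ref{prop:cells}, the $r$-links in $M^*$ contain a forest on the $r$-nodes with at least $n_r-t_r-b_r$ edges. Root each of its trees, at $*$ if the tree contains $*$, and label nodes by depth. Every edge of the forest now defines a claim at scale $r$.

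Let $X^*$ contain all deletion items and, for each arc of $M^*$, one insertion item carrying the claims just defined for that arc. Parallel arcs get different copy numbers. This set is conflict-free, and it is a circulation because $\partial M^*=\partial M$. Its value satisfies
\begin{align*}
\val(X^*)&\ge c_\alpha(M)-\lambda\bigl(D-\kappa(M)\bigr)-D+\lambda\bigl((1-\eta)\kappa(M)-\eta D-2\eta\Lambda\bigr)\\
&\ge c_\alpha(M)+2\lambda\kappa(M)-(1+\lambda)D-6\eta(\Lambda+D).
\end{align*}
If the algorithm fails, then $\val(X^*)\le\eta\,d(X^*)\le\eta(\Lambda+D)$. The theorem follows, since $7\eta(\Lambda+D)\le42\eta\,\OPT$.
\end{proof}

\section{The new algorithm}

We now combine \textsc{Improve} with a rising price, as shown in Figure~\ref{fig:algo}.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.85\textwidth}
\begin{tabbing}
\quad\=\quad\=\quad\=\kill
\underline{$\textsc{Sweep}(\alpha)$:}\\
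\>$M\gets M_0$\\
\>for $\lambda=0,\eta,2\eta,\dots,2\alpha$\\
\>\>if $\Phi_{\alpha,\lambda}(M_0)<\Phi_{\alpha,\lambda}(M)$ then $M\gets M_0$\\
\>\>while $\textsc{Improve}(M,\alpha,\lambda)$ returns a state $M'$\\
\>\>\>$M\gets M'$\\
\>return $M$\\[1ex]
\underline{$\textsc{StackerCrane}(V,d,R)$:}\\
\>$W_1\gets$ the tour obtained from $\textsc{Sweep}(1)$ by doubling\\
\>$W_2\gets$ the tour obtained from $\textsc{Sweep}(1/2)$ by parity correction\\
\>return the cheaper of $W_1$ and $W_2$
\end{tabbing}
\end{minipage}}
\caption{The algorithm for instances satisfying \eqref{eq:integral}. The tours are built in Lemma~\ref{lem:tours}.}
\label{fig:algo}
\end{figure}

\subsection{Raising the Price}

\begin{lemma}\label{lem:sweep}
$\textsc{Sweep}(\alpha)$ runs in polynomial time. For every $\rho\in[0,1]$, its output $M$ satisfies
\[
\Phi_{\alpha,2\alpha}(M)\le\alpha(1-\rho)A+\bigl(\rho+\alpha+\alpha(1-\rho)^2\bigr)D+44\eta\,\OPT .
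\]
\end{lemma}

\begin{proof}
Whenever \textsc{Improve} is called,
\begin{equation}\label{eq:start}
\Phi_{\alpha,\lambda}(M)\le\Phi_{\alpha,\lambda}(M_0)\le\alpha A+\lambda D\le2\,\OPT,
\end{equation}
so Theorem~\ref{thm:improve} applies. The potential is a nonnegative multiple of $\eta/2$. There are thus at most $4\,\OPT/\eta$ improvements at each price, which is polynomial by \eqref{eq:integral}.

Let $\varphi_\lambda$ and $\kappa_\lambda$ be the potential and the connection cost at the end of the round with price $\lambda$. Theorem~\ref{thm:improve} says that
\[
\varphi_\lambda+\lambda\kappa_\lambda\le(1+\lambda)D+42\eta\,\OPT .
\]
The next round starts from this state or a better one, so $\varphi_{\lambda+\eta}\le\varphi_\lambda+\eta\kappa_\lambda$. Hence
\[
(\lambda+\eta)\varphi_{\lambda+\eta}-\lambda\varphi_\lambda
\le\eta(\varphi_\lambda+\lambda\kappa_\lambda)+\eta^2\kappa_\lambda
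\le\eta(1+\lambda)D+43\eta^2\,\OPT .
\]
It follows that $g(\lambda)=\lambda\varphi_\lambda-(\lambda+\lambda^2/2)D$ grows by at most $43\eta^2\,\OPT$ in each of the $2\alpha/\eta$ price increases.

By \eqref{eq:start}, every price $\sigma$ used by the algorithm has $g(\sigma)\le f(\sigma)$, where
\[
f(\sigma)=\sigma(\alpha A-D)+\sigma^2D/2 .
\]
Moreover $|f'|\le\OPT$ on $[0,2]$. So for every real $\sigma\in[0,2\alpha]$,
\[
g(2\alpha)\le f(\sigma)+(86\alpha+1)\eta\,\OPT\le f(\sigma)+88\alpha\eta\,\OPT .
\]
Take $\sigma=2\alpha(1-\rho)$ and divide by $2\alpha$. This gives
\[
\varphi_{2\alpha}\le(1+\alpha)D+(1-\rho)(\alpha A-D)+\alpha(1-\rho)^2D+44\eta\,\OPT,
\]
which is the stated bound.
\end{proof}

\subsection{From a State to a Tour}

The next lemma extends the two constructions of \cite{FHK78} to arbitrary states. A \emph{$T$-join} is an edge set whose odd-degree vertices are exactly those of $T$. In a connected graph with nonnegative weights, a minimum-weight $T$-join can be found in polynomial time whenever $|T|$ is even \cite{EJ73}.

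\begin{lemma}\label{lem:tours}
From a state $M$ one can compute in polynomial time
\begin{enumerate}
\item by doubling, a tour of cost at most $A+\Phi_{1,2}(M)$;
\item by parity correction, a tour of cost at most $\frac32A+\frac12D+\Phi_{1/2,1}(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be a connecting edge set of length $\kappa(M)$. Adding both orientations of every edge of $K$ to $R+M$ proves the first statement.

For the second, let $a$ be the total length of the marked arcs, and let $T$ be the set of odd-degree vertices of $K$. Take the complete graph on $V$ with weights $d$, and add a \emph{free} edge of weight zero parallel to each marked arc. Let $J$ be a minimum-weight $T$-join in this graph.

To bound its weight, take $R+M^*$ without directions, and replace each request whose return is marked by the corresponding free edge. This multigraph has weight $A-a+D$. It is connected, so it contains a $T$-join. All its degrees are even, so the remaining edges form a $T$-join as well. Repeated edges can be cancelled in pairs. Hence $J$ has weight at most $(A-a+D)/2$.

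All degrees of $K+J$ are even, so it can be oriented as a circulation. Add this circulation to $R+M$, with one exception: if a free edge is oriented against its marked arc, delete the marked arc instead of adding the edge. The result is a circulation. It is connected, because each deleted arc is parallel to a request.

Do the same with the reverse orientation. A free edge adds the length of its marked arc in one of the two results and subtracts it in the other. The average cost of the two tours is therefore at most
\[
A+d(M)+\kappa(M)+\tfrac12(A-a+D)=\tfrac32A+\tfrac12D+c_{1/2}(M)+\kappa(M).
\]
Return the cheaper one.
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a deterministic polynomial-time algorithm for SCP whose tour, for every $\rho\in[0,1]$, costs at most
\begin{equation}\label{eq:main}
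\min\Bigl\{(2-\rho)A+(2-\rho+\rho^2)D,\ \ \bigl(2-\tfrac\rho2\bigr)A+\tfrac{3+\rho^2}{2}D\Bigr\}+\eps\,\OPT .
\end{equation}
In particular, its approximation ratio is at most $(9-\sqrt6)/4+\eps$. If $A\ge D$, the ratio is at most $3/2+\eps$.
\end{theorem}

\begin{proof}
Under assumption \eqref{eq:integral}, combine Lemmas~\ref{lem:sweep} and~\ref{lem:tours}. The choice $\alpha=1$ gives the first expression in \eqref{eq:main} and $\alpha=\frac12$ gives the second, each with error $44\eta\,\OPT$.

For a general instance, choose an integer $1/\eta\ge\max\{4,96/\eps\}$. Doubling applied to $M_0$ gives a tour of cost $\Omega=2A+2\kappa(\emptyset)$, so $\OPT\le\Omega\le2\,\OPT$. We may assume $\Omega>0$. Put $\mu=\eta\Omega/p$ and run the algorithm on the metric $d'=\lceil d/\mu\rceil$. Both $R$ and $M^*$ have at most $p$ arcs, so the rounded instance satisfies
\[
\mu A'\le A+2\eta\,\OPT,\qquad \mu D'\le D+2\eta\,\OPT,\qquad \OPT'\le p/\eta+2p .
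\]
Thus \eqref{eq:integral} holds, and $\mu\,\OPT'\le2\,\OPT$. We have $d\le\mu d'$, and the coefficients of $A$ and $D$ in \eqref{eq:main} are at most $2$. The total error in the original metric is therefore at most $(8+88)\eta\,\OPT\le\eps\,\OPT$. This proves \eqref{eq:main}.

Let $\delta=D/\OPT$, $\rho_1=(\sqrt6-1)/2$ and $\rho_2=\rho_1-\frac12$. Note that $1-\rho_2-\rho_2^2=\rho_1$. After division by $\OPT$, the first expression at $\rho_1$ and the second at $\rho_2$ equal
\[
2-\rho_1+\rho_1^2\delta
\qquad\text{and}\qquad
2-\frac{\rho_2}{2}-\frac{\rho_1\delta}{2}.
\]
The first increases with $\delta$ and the second decreases. At $\delta=1/(2\rho_1)$ both equal $2-\rho_1/2=(9-\sqrt6)/4$, so their minimum never exceeds this number. Finally, $\rho=1$ gives $A+2D$, which is at most $\frac32\OPT$ when $A\ge D$.
\end{proof}

\section{Discussion}

The ratio $(9-\sqrt6)/4+\eps$ extends to some more general routing problems. A depot, or any other vertex that must be visited, is a loop request.

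We can also require some edges of $G$ to be traversed, in either direction. Subdivide each such edge into $m$ equal segments, and put a loop request at all $m+1$ points. This does not increase the optimum. A tour of the new instance misses at most one segment of each required edge. Adding the missed segments in both directions costs at most $2\,\OPT/m$. The net flow is the same on all segments of an edge. If it is nonzero, keep that many traversals of the whole edge. If it is zero, every segment is used at least twice, and we keep one traversal in each direction. This gives a feasible tour of no greater cost, and it suffices to take $m$ large.

The algorithm is of theoretical interest only. The depth $H$ in Proposition~\ref{prop:packing} is exponential in a power of $1/\eps$, and it appears in the exponent of the running time. Two questions remain.
\begin{enumerate}
\item Can SCP be approximated within $3/2+\eps$ on all instances? Theorem~\ref{thm:main} achieves this when $A\ge D$, and the second bound in \eqref{eq:fhk} does so when $A$ is negligible. The worst case of our analysis is $A=(\sqrt6-2)D$. One source of loss is \eqref{eq:loss}, which charges for a deleted arc even when other arcs provide the same connection.
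\item Can the improving exchanges be found in time $f(\eps)\,p^{O(1)}$, or can a comparable ratio be reached using only flows and matchings?
\end{enumerate}

\end{document}
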